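\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem{conjecture}[equation]{Conjecture}
\newtheorem{prior}{Theorem}
\renewcommand{\theprior}{\Alph{prior}}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\cR}{\mathcal R}
\newcommand{\cG}{\mathcal G}
\newcommand{\sg}{\mathsf g}
\DeclareMathOperator{\den}{den}

\title[Carleson's operator along polynomials]{Sparse Bounds for Carleson's Operator\\ along Polynomial Sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $P$ be a polynomial with integer coefficients, and let
$C_Pf(x)=\sup_\theta\lvert\sum_{n\ne0}e^{2\pi i\theta P(n)}f(x-P(n))/n\rvert$.
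We prove that $C_P$ is bounded on $\ell^2(\Z)$, and that it satisfies a sparse bound, hence weighted inequalities. The same estimates prove the Wiener--Wintner theorem along $P$, and in particular along the squares.
\end{abstract}

\maketitle

\section{Introduction}

Lacey and Spencer \cite{LS} found sparse bounds for two kinds of singular integrals: those with an oscillating phase, and those carried by a random set of integers of zero density. In this paper both features are present at once. The frequency of oscillation is chosen freely at every point, and the random set is replaced by the set it models, the values of a polynomial. The results come first, and their history afterwards.

A collection $\mathcal S$ of intervals in $\Z$ is \emph{sparse} if there are pairwise disjoint sets $E_I\subset I$, $I\in\mathcal S$, with $|E_I|\ge|I|/2$. The associated \emph{sparse form} is
\[
\Lambda_r(f,g)=\sum_{I\in\mathcal S}\langle f\rangle_{I,r}\langle g\rangle_{I,r}|I|,\qquad
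\langle f\rangle_{I,r}^r=\frac1{|3I|}\sum_{x\in3I}|f(x)|^r .
\]

Throughout, $P$ is a polynomial with integer coefficients of degree $d\ge 1$, and $e(t)=e^{2\pi it}$. Carleson's operator along $P$ is
\[
C_Pf(x)=\sup_{\theta\in\T}\Bigl|\sum_{n\ne0}\frac{e(\theta P(n))}{n}f(x-P(n))\Bigr| .
\]
The model case is $P(n)=n^3$. Each of the two ingredients of $C_P$ is understood in isolation.

\begin{prior}
Let $1<p<\infty$. If $P(n)=n$, then $C_P$ is bounded on $\ell^p$. For any $P$, the operator with $\theta$ fixed is bounded on $\ell^p$.
\end{prior}

The first statement is the theorem of Carleson and Hunt \cite{Car,Hunt}, transferred to $\Z$ as in \cite{CP}. The second is due to Arkhipov and Oskolkov \cite{AO} for $p=2$, and to Ionescu and Wainger \cite{IW} in general.

\begin{theorem}\label{t:main}
For every $P$, the operator $C_P$ is bounded on $\ell^2(\Z)$. Moreover, there is $1<r<2$, depending on $P$, such that for all finitely supported $f,g$ there is a sparse form with
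\[
|\langle C_Pf,g\rangle|\lesssim\Lambda_r(f,g).
\]
\end{theorem}

\begin{corollary}\label{c:wtd}
Let $r<p<r'$. Then $C_P$ is bounded on $\ell^p(w)$ whenever $w\in A_{p/r}$ and $w^{1-p'}\in A_{p'/r}$.
\end{corollary}

Our $r$ is close to $2$, so we do not reach the full range of exponents that one expects.

\begin{conjecture}
The operator $C_P$ is bounded on $\ell^p$ for all $1<p<\infty$.
\end{conjecture}

\bigskip
The second result concerns an invertible ergodic transformation $T$ of a probability space, and the averages
\[
A_N^\theta f(x)=\frac1N\sum_{n=1}^Ne(\theta P(n))f(T^{P(n)}x).
\]

\begin{prior}\label{t:B}
\textup{(i)} For $p>1$, the maximal function $\sup_NA_N^0|f|$ is bounded on $L^p$, and $A_N^0f$ converges almost everywhere \cite{B1}.
\textup{(ii)} If $P(n)=n$ and $f\in L^2$ is orthogonal to all eigenfunctions of $T$, then $\sup_\theta|A_N^\theta f|\to0$ almost everywhere \cite{B2}.
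\end{prior}

Applied to a product with a rotation, Bourgain's theorem \cite{B1} gives convergence for each fixed $\theta$, off a null set that depends on $\theta$. The theorem of Wiener and Wintner \cite{WW} says that for $P(n)=n$ a single null set will do. This holds along every polynomial.

\begin{theorem}\label{t:WW}
Let $f\in L^p$, $p>1$. For almost every $x$, the averages $A_N^\theta f(x)$ converge for all $\theta$. If $f$ has conditional expectation zero on the Kronecker factor, then $\sup_\theta|A_N^\theta f(x)|\to0$ almost everywhere.
\end{theorem}

\bigskip
Sparse bounds on sets of zero density begin with \cite{LS}, where $n$ is selected with probability $|n|^{-\alpha}$. The choice $\alpha=1-1/d$ models the $d$th powers. Culiuc, Kesler and Lacey \cite{CKL} treated the cubes themselves, without modulation. Maximal modulations on thin sets were first studied with $\theta$ confined to a small set, by Krause and Lacey \cite{KL} for random sets and by Cladek, Henriot, Krause, {\L}aba and Pramanik \cite{CHKLP} for the primes. The Wiener--Wintner theorem along the primes is recent \cite{FFKLMS}. Eisner and Krause \cite{EK} proved uniform results for polynomial averages twisted by $e(\theta n)$, again with $\theta$ restricted. The operators of Krause and Roos \cite{KR} have a polynomial phase, but are carried by all of $\Z$. We know of no earlier case of either theorem with $d\ge2$, apart from polynomials for which the kernel of $C_P$ cancels to a summable one.

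The difficulty is that $C_P$ is invariant under modulation of $f$, while an integer has so few representations as $P(n)-P(m)$ that a direct $TT^*$ argument finds nothing to cancel. On the minor arcs we show that a maximizing choice of $\theta(x)$ must take one value often. This uses the inverse theory of the Gowers norms \cite{KKL,Leng,LSS}, and follows the degree-lowering strategy of \cite{PP,PSS,KKL2}. On the major arcs we prove a maximal inequality for the complete exponential sums of $P$, and combine it with the variational Carleson theorem \cite{OSTTW,DDU}. Passing to many frequencies by way of variation is an idea of Bourgain \cite{B1}, used for modulated operators in \cite{DLTT}. The single scale errors are summed by interpolation, as in \cite{LS}.

\section{Proof of Theorem~\ref{t:main}}

Constants may depend on $P$ and on the bump functions chosen below. The letters $c$ and $C$ denote small and large positive constants. We write $\E$ for an average, $[H]=\{1,\dots,H\}$, and $\|t\|$ for the distance from $t$ to $\Z$. For a function $\nu$ on $\Z$, put
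\[
C[\nu]f(x)=\sup_\theta\Bigl|\sum_u\nu(u)e(\theta u)f(x-u)\Bigr| .
\]
Let $M$ be the uncentered maximal operator on $\Z$, let $M_rf=(M|f|^r)^{1/r}$, and let
\[
B_r(f,g)=\sum_xM_rf(x)\,M_rg(x).
\]
This increases with $r$, and $B_r(f,g)\lesssim\|f\|_2\|g\|_2$ if $r<2$. By Proposition~\ref{p:sparse}, it is enough to find $r<2$ with
\begin{equation}\label{e:goal}
\langle C_Pf,|g|\rangle\lesssim B_r(f,g).
\end{equation}

Fix a smooth $\psi$ with compact support in $\R\setminus\{0\}$. With $N=2^k$ and $X=N^d$, set
\[
\mu_k=\frac1N\sum_n\psi(n/N)\delta_{P(n)},\qquad
\kappa_k(u)=\frac1N\sum_{t\in\R:\,P(t)=u}\frac{\psi(t/N)}{|P'(t)|}.
\]
For $k\ge k_0$, the function $\kappa_k$ is smooth and supported where $|u|\simeq X$, with $|\kappa_k^{(i)}|\lesssim_iX^{-1-i}$.

Let $\cR_j\subset\T$ be the set of fractions with reduced denominator in $[2^j,2^{j+1})$. It has at most $4^{j+1}$ elements. Define
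\[
S(a/q)=\E_{n\bmod q}\,e(-aP(n)/q),\qquad\Omega_j(u)=\sum_{\rho\in\cR_j}S(\rho)e(\rho u).
\]

Call a real polynomial $\sum\alpha_ly^l$ \emph{$W$-major at scale $Y$} if there is $1\le q\le W$ with $\|q\alpha_l\|\le WY^{-l}$ for all $l\ge1$. Weyl's inequality, in the form of \cite[Proposition 4.3]{GT}, says that a polynomial $\phi$ of bounded degree with $|\E_{n\in[Y]}e(\phi(n))|\ge\delta$ is $C\delta^{-C}$-major at scale $Y$. It gives $|S|\lesssim2^{-cj}$ on $\cR_j$, and the usual approximation
\begin{equation}\label{e:circle}
\Bigl\|\widehat{\mu_k}-\sum_{j\le J}\widehat{\kappa_k\Omega_j}\Bigr\|_\infty\lesssim2^{-cJ},\qquad2^J\le N^c.
\end{equation}
Indeed, the sum is $\sum_\rho S(\rho)\widehat{\kappa_k}(\xi-\rho)$, and $|\widehat{\kappa_k}(\xi)|\lesssim(1+X\|\xi\|)^{-10}$. Suppose $\xi$ is within $2^J/X$ of one of these fractions $\rho$. Splitting $n$ into residue classes and comparing sums with integrals gives $\widehat{\mu_k}(\xi)=S(\rho)\widehat{\kappa_k}(\xi-\rho)+O(4^J/N)$, and the other fractions are negligible. For all other $\xi$ both terms in \eqref{e:circle} are $O(2^{-cJ})$, the first by Weyl's inequality.

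Put $k_j=k_0+j^3$, and define $E_k$ by
\begin{equation}\label{e:dec}
\mu_k=\sum_{j:\,k_j\le k}\kappa_k\Omega_j+E_k .
\end{equation}
Fix an even, smooth $\varphi\ge0$ supported in $[-1,1]$, with integral one. For a constant $C_1$ to be chosen, set
\[
L_j=2^{C_1(j^2+1)},\qquad K_j(u)=\frac{1-\widehat\varphi(u/L_j)}u,\qquad T_j=C[K_j\Omega_j],
\]
where $K_j(0)=0$. We take $k_0$ large in terms of $C_1$. The two main estimates are these.

\begin{lemma}\label{l:major}
If $C_1$ is large, there is $r<2$ with $\langle T_jf,|g|\rangle\lesssim2^{-cj}B_r(f,g)$.
\end{lemma}

\begin{lemma}\label{l:minor}
There is $r<2$ with $\langle C[E_k]f,|g|\rangle\lesssim e^{-k^c}B_r(f,g)$.
\end{lemma}

For Theorem~\ref{t:main} we take $\psi(t)=\chi(t)/t$, where $\chi$ is even and $\sum_{k\in\Z}\chi(t/2^k)=1$ for $t\ne0$. The operator $T_j$ controls everything that involves $\Omega_j$.

\begin{lemma}\label{l:dom}
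For any $\psi$ and $k\ge k_j$, we have $C[\kappa_k\Omega_j]f\lesssim T_jf$ pointwise. For $\psi(t)=\chi(t)/t$, the same holds with $\kappa=\sum_{k\ge k_j}\kappa_k$ in place of $\kappa_k$.
\end{lemma}

\begin{proof}
If $\nu=K_j\widehat\sigma$ for a finite measure $\sigma$, then $C[\nu\Omega_j]f\le\|\sigma\|T_jf$, because the supremum absorbs modulations. On the support of $\kappa_k$ the ratio $|u|/L_j$ is large. So $\kappa_k/K_j$ is a smooth bump of bounded height at scale $X$, and its Fourier transform has bounded $L^1$ norm.

For $\kappa$, put $Y=2^{dk_j}$. If $|u|\ge CY$, then
\[
u\kappa(u)=\sum_{P(t)=u}\frac{P(t)}{t|P'(t)|}.
\]
Each term is $d^{-1}\operatorname{sgn}P'(t)$ plus a power series in $1/t$ with no constant term. The leading terms add up to a constant $c_P$ that does not depend on the sign of $u$. It is $\pm1/d$ for odd $d$, and $0$ for even $d$. Thus $m=\kappa/K_j-c_P$ satisfies
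\[
|m^{(i)}(u)|\lesssim(Y+|u|)^{-i}(1+|u|/Y)^{-1/d},\qquad i\le2 ,
\]
and a dyadic decomposition gives $\|\widehat m\|_1\lesssim1$.
\end{proof}

The kernel of $C_P$ is $\sum_{k\ge k_0}\mu_k$ plus a finitely supported function. By \eqref{e:dec} and Lemma~\ref{l:dom},
\[
C_Pf\lesssim Mf+\sum_{j\ge0}T_jf+\sum_{k\ge k_0}C[E_k]f .
\]
Lemmas \ref{l:major} and \ref{l:minor} now give \eqref{e:goal}.

\section{Major Arcs}

Fix $j$, and write $Q=2^j$, $\cR=\cR_j$, $\Omega=\Omega_j$, $L=L_j$, $K=K_j$. For a function $F$ on $\T$ and $v\in\Z$, define
\[
\mathcal MF(v)=\sup_\theta\Bigl|\sum_{\rho\in\cR}S(\rho)e(\rho v)F(\theta+\rho)\Bigr| .
\]
All the arithmetic is in the first of the next two Lemmas. In the second, $V^\tau$ is the $\tau$-variation over $[0,1]$, and $\varphi_L(t)=L\varphi(Lt)$. Both Lemmas are trivial for $j=0$.

\begin{lemma}\label{l:arith}
There is an integer $C_0$ such that, with $H=Q^{C_0}$, every finitely supported $F$ satisfies
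\[
\E_{v\in[H]}\mathcal MF(v)^2\lesssim Q^{-c}\sum_\beta|F(\beta)|^2 .
\]
\end{lemma}

\begin{lemma}\label{l:chain}
If $C_1$ is large, there is $\tau>2$ such that for every continuous $\Phi$ on $\T$,
\[
\E_{v\in[H]}\mathcal M(\Phi-\varphi_L*\Phi)(v)^2\lesssim Q^{-c}\,V^\tau(\Phi)^2 .
\]
\end{lemma}

We use them together with the variational Carleson theorem of \cite{OSTTW}, in the sparse form proved by Di Plinio, Do and Uraltsev \cite{DDU}.

\begin{prior}\label{t:DDU}
Let $\tau>2$ and $r>\tau'$. For $F\in C_0^\infty(\R)$, let $\mathcal V_\R F(x)$ be the $\tau$-variation of $\beta\mapsto\int_{-\infty}^\beta\widehat F(\xi)e(\xi x)\,d\xi$. For each $G\in C_0^\infty(\R)$, the pairing $\langle\mathcal V_\R F,G\rangle$ is dominated by a sparse form with $L^r$ averages of $F$ and $L^1$ averages of $G$. In particular it is $\lesssim\int M_rF\,MG$.
\end{prior}

\begin{proof}[Proof of Lemma~\ref{l:major}]
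Let $\Phi_x(\beta)=\sum_{u\ne0}e(\beta u)f(x-u)/u$ and $\mathcal Vf(x)=V^\tau(\Phi_x)$. We first transfer Theorem~\ref{t:DDU} to $\Z$. For $0\le\beta\le1$,
\[
\int_0^\beta\widehat f(\xi)e(\xi x)\,d\xi=\beta f(x)+\frac{\Phi_x(\beta)-\Phi_x(0)}{2\pi i}.
\]
Choose $\phi\in C_0^\infty$ and a Schwartz function $\zeta$ with $\widehat\phi\,\widehat\zeta=1$ on $[0,1]$, and put $F=\sum_yf(y)\phi(\cdot-y)$. Then $\mathcal Vf\lesssim|f|+|\zeta|*\mathcal V_\R F$ on $\Z$. Apply Theorem~\ref{t:DDU} and monotone convergence with $G=\sum_x|g(x)||\zeta(x-\cdot)|$. At a point $t$ we have $M_rF\lesssim M_rf(\lfloor t\rfloor)$ and $MG\lesssim Mg(\lfloor t\rfloor)$. Hence
\begin{equation}\label{e:V}
\langle\mathcal Vf+Mf,|g|\rangle\lesssim B_r(f,g),\qquad r>\tau'.
\end{equation}

Now put $F_x=\Phi_x-\varphi_L*\Phi_x$, so that $F_x(\beta)=\sum_uK(u)e(\beta u)f(x-u)$. For $v\in[H]$,
\[
T_jf(x+v)=\sup_\theta\Bigl|\sum_u\Omega(u+v)K(u+v)e(\theta u)f(x-u)\Bigr| .
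\]
We have $|K'(u)|\lesssim(L+|u|)^{-2}$ and $|\Omega|\lesssim Q^2$, and we may assume $L\ge HQ^3$. Replacing $K(u+v)$ by $K(u)$ and expanding $\Omega$ therefore gives
\[
T_jf(x+v)\le\mathcal MF_x(v)+CQ^{-1}Mf(x).
\]
By Lemma~\ref{l:chain}, the $L^2$ average of this over $v\in[H]$ is $\lesssim Q^{-c}(\mathcal Vf+Mf)(x)$. Its maximum is trivially $\lesssim Q^2(\mathcal Vf+Mf)(x)$. If $r<2$ is close to $2$, the $L^{r'}$ average is then still $\lesssim Q^{-c}(\mathcal Vf+Mf)(x)$. With $\tilde g(x)=(\E_{v\in[H]}|g(x+v)|^r)^{1/r}$, H\"older's inequality gives
\[
\langle T_jf,|g|\rangle=\sum_x\E_vT_jf(x+v)|g(x+v)|\lesssim Q^{-c}\langle\mathcal Vf+Mf,\tilde g\rangle .
\]
Since $M_r\tilde g\lesssim M_rg$, the Lemma follows from \eqref{e:V}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{l:arith}]
\emph{Reduction to correlations.} Choose $\theta=\theta(v)$ attaining the supremum. Let $U$ be the resulting linear map from $\ell^2(\T)$, with counting measure, to $L^2([H])$, with normalized measure. Given $g$ of norm one, let $g_\theta$ be its restriction to $\{v:\theta(v)=\theta\}$, and expand
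\[
\|U^*g\|^2=\sum_{\theta,\theta'}\langle U^*g_\theta,U^*g_{\theta'}\rangle .
\]
Only pairs with $\lambda=\theta-\theta'\in\cR-\cR$ contribute, so $\den\lambda\le4Q^2$.

Fix $c_0>0$ with $|S|\lesssim Q^{-c_0}$ on $\cR$. Since $H\ge Q^2$, the large sieve gives $\|U^*g_\theta\|\lesssim Q^{-c_0}\|g_\theta\|$. So the pairs with $\den\lambda\le R:=Q^{c_0/2}$ contribute $O(R^2Q^{-2c_0})=O(Q^{-c_0})$. For the other pairs, the kernel of $UU^*$ at $(v,v')$ has modulus $|\cG(v-v',\lambda)|$, where
\[
\cG(h,\lambda)=\E_y\,\Omega(y)\Omega(y+h)e(-\lambda y)
\]
and $\E_y$ is the mean over a period. By Schur's test, it remains to prove
\begin{equation}\label{e:corr}
\E_{|h|<H}\max_{R<\den\lambda\le4Q^2}|\cG(h,\lambda)|\lesssim Q^{-c}.
\end{equation}

\emph{Local estimates.} Write $\Omega=\sum_{Q\le q<2Q}\omega_q$, where $\omega_q$ collects the fractions with reduced denominator $q$. Then $\omega_q$ is real, and multiplicative in $q$. For a prime $p$, the sum $(\omega_1+\omega_p+\dots+\omega_{p^i})(u)$ counts the solutions of $P(n)\equiv u\bmod p^i$. Put $\gamma_q(h)=\E_y\omega_q(y)\omega_q(y+h)$. We need three facts, in which $\|\cdot\|_1$ is the mean of the absolute value.

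(a) We have $\|\omega_p\|_\infty\lesssim1$, and so $\|\gamma_p\|_\infty\lesssim1$. Also $\E\gamma_p=0$, and $\E\gamma_p^2=\sum_{a\ne0}|S(a/p)|^4\lesssim1/p$ by Weil's bound.

(b) For $i,i'\in\{0,1\}$, $p\nmid a$ and every $h$,
\[
|\E_y\omega_{p^i}(y)\omega_{p^{i'}}(y+h)e(-ay/p)|\lesssim p^{-1/2}.
\]
Beyond Weil's bound, this needs only the estimate $O(\sqrt p)$ for the sum of $e(-aP(n)/p)$ over the curve $P(n')-P(n)=h$ in $\mathbb F_p^2$. Bombieri's theorem \cite[Theorem 6]{Bom} gives this bound for a polynomial phase that is nonconstant on each geometric component of a curve, when $p$ is large in terms of the degrees. Here $P(n)$ is nonconstant on each component, since its level sets on the curve are finite.

(c) For $i\ge2$, we have $\|\omega_{p^i}\|_1\lesssim p^{-\max(1,\,i/3d)}$. To see this, put $m=\lfloor i/2\rfloor$. By Hensel's lemma, the image under $P$ of Haar measure on $\{n\in\Z_p:p^m\nmid P'(n)\}$ has a density of period $p^{2m-1}$, so it contributes nothing to $\omega_{p^i}$. The remaining $n$ have measure $\lesssim\min(p^{-1},p^{-m/d})$.

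\emph{The squarefree part.} Expand $\cG=\sum_{q,q'}\cG_{q,q'}$, where $\cG_{q,q'}$ is formed with $\omega_q$ and $\omega_{q'}$. By the Chinese remainder theorem each term is a product of local factors. Put $n=\den\lambda$. At a prime not dividing $n$, the local factor vanishes unless $q$ and $q'$ have the same exponent. Let $u$ be the product of the primes not dividing $n$ at which this exponent is one, and write $q=ub$, $q'=ub'$. Then
\begin{equation}\label{e:split}
\cG(h,\lambda)=\sum_{b,b'}\cG_{b,b'}(h,\lambda)\sum_u\gamma_u(h).
\end{equation}
The inner sum is over squarefree $u$ coprime to $nbb'$ with $ub,ub'\in[Q,2Q)$. There are $O(Q^4)$ such sums.

Let $\epsilon>0$ be small and $m=\lceil10/\epsilon\rceil$. Expand the $2m$th power of an inner sum and average over a full period. By (a), a term survives only if no prime occurs exactly once, and the total is at most
\[
\prod_{p<2Q}(1+C_m/p)\lesssim(\log2Q)^{C_m}.
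\]
There are at most $(2Q)^{2m}$ terms, each with size and period at most $(2Q)^{2m}$. So with $C_0=6m$ the same bound holds for the average over $|h|<H$. By Markov's inequality, all the inner sums are at most $Q^\epsilon$ outside a set of $h$ of density $O(Q^{-10})$. That set is harmless in \eqref{e:corr}, since $|\cG|\lesssim Q^2$.

\emph{The other primes.} Call $p$ singular for $(b,b')$ if $p^2$ divides both numbers. Let $z,z'$ be the parts of $b,b'$ made of singular primes. The local factors at these primes have product at most
\[
Z_{z,z'}(h)=\E_y|\omega_z(y)\omega_{z'}(y+h)|
\]
in modulus, and it vanishes unless the part of $n$ made of these primes divides $zz'$.

Every other prime factor of $bb'$ divides $n$. At a nonsingular prime with $p^l\,\|\,n$, the exponents $(i,i')$ of $(b,b')$ have $\min(i,i')\le1$, and the local factor vanishes unless $\max(i,i')\ge l$. By (a), (b) and (c), the sum of its modulus over all such $(i,i')$ is at most $Cp^{-l/3d}$. The factors $C$, one for each prime dividing $n$, have product $\lesssim Q^\epsilon$.

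Put $c_1=1/(24d)$. For $h$ outside the exceptional set and $n>R$, \eqref{e:split} now gives
\[
|\cG(h,\lambda)|\lesssim Q^{2\epsilon}R^{-c_1}\sum_{z,z'}(zz')^{c_1}Z_{z,z'}(h).
\]
Here $z,z'<2Q$ run over powerful numbers with the same prime factors, so the right side does not depend on $\lambda$. Each $Z_{z,z'}$ is nonnegative, with period $O(Q^2)$ and mean $\|\omega_z\|_1\|\omega_{z'}\|_1$. By (c), the average of the last sum over $|h|<H$ is
\[
\lesssim\prod_p\Bigl(1+\Bigl(\sum_{i\ge2}p^{c_1i}\|\omega_{p^i}\|_1\Bigr)^2\Bigr)\le\prod_p(1+Cp^{-3/2})\lesssim1 .
\]
Taking $\epsilon=c_0c_1/8$ proves \eqref{e:corr}.
\end{proof}

In the next proof, the sets $\theta(v)+\cR$ may come close to each other without meeting. We separate each $\theta(v)$ into an exact rational part and a small real offset. This is possible on clusters of small diameter, which we find by the ball-growing argument familiar from \cite{LiSa}.

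\begin{proof}[Proof of Lemma~\ref{l:chain}]
Assume $V^\tau(\Phi)=1$, put $F=\Phi-\varphi_L*\Phi$, and choose $\theta(v)$ attaining $\mathcal MF(v)$. Let $\ell=1+\log_2H$. Join $v,v'\in[H]$ by an edge if $\theta(v)+\cR$ and $\theta(v')+\cR$ are at distance at most $1/L$.

Pick a vertex, and take the least $i$ for which the ball of radius $i+1$ about it has at most twice as many vertices as the ball of radius $i$. Then $i\le\ell$. Call the smaller ball a \emph{cluster}, remove the larger ball from the graph, and repeat until nothing is left. The clusters obtained form a \emph{class}. They contain at least half of the vertices, and no edge joins two of them. Repeating this with the vertices not yet in clusters, we partition $[H]$ into at most $\ell$ classes. As $\ell\lesssim j$, it is enough to estimate the contribution of one class.

Let $Z$ be a cluster with center $v_0$. For $v\in Z$ we can write
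\[
\theta(v)=\tilde\theta(v)+\xi(v),\qquad|\xi(v)|\le\ell/L,
\]
where $\tilde\theta(v)-\theta(v_0)$ is a sum of at most $2\ell$ elements of $\pm\cR$. The set $\mathcal B_Z=\{\tilde\theta(v)+\rho:v\in Z,\ \rho\in\cR\}$ is $(2Q)^{-4\ell-2}$-separated. For $C_1$ large, the arcs of radius $2\ell/L$ about its points are therefore disjoint.

Each of these arcs contains a point $\theta(v)+\rho$ with $v\in Z$, and such points from different clusters of the class are more than $1/L$ apart. So the arcs from the whole class have overlap $O(\ell)$, and they split into $O(\ell)$ disjoint families. If $a_{Z,\beta}$ is the $\tau$-variation of $\Phi$ on the arc about $\beta\in\mathcal B_Z$, it follows that
\begin{equation}\label{e:arcs}
\sum_Z\sum_{\beta\in\mathcal B_Z}a_{Z,\beta}^\tau\lesssim\ell .
\end{equation}
On $|\xi|\le\ell/L$, the function $F(\beta+\xi)$ has modulus and $\tau$-variation at most $2a_{Z,\beta}$.

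Order $Z$ by the value of $\xi(v)$. For $0\le i\le\ell$, cut it into consecutive blocks of $2^i$ elements, the last possibly shorter. For a block $D$ of level $i$, let $\xi_D=\min_D\xi$, and let $D'$ be the block of level $i+1$ containing it. Define $F_D$ on $\mathcal B_Z$ by
\[
F_D(\beta)=F(\beta+\xi_D)-F(\beta+\xi_{D'}),
\]
omitting the second term at level $\ell$, and let $F_D=0$ elsewhere. By telescoping,
\[
F(\theta(v)+\rho)=\sum_{D\ni v}F_D(\tilde\theta(v)+\rho),
\]
with one block $D$ from each level.

Fix a level. The nondegenerate intervals $[\xi_{D'},\xi_D]$ of one cluster do not overlap, so \eqref{e:arcs} gives $\sum_{Z,D,\beta}|F_D(\beta)|^\tau\lesssim\ell$. This sum has $O(H^2Q^2)$ terms. The blocks of this level are disjoint, so Lemma~\ref{l:arith} and H\"older's inequality bound the squared $L^2([H])$ norm of their contribution by
\[
\sum_{Z,D}\E_v\mathcal MF_D(v)^2\lesssim Q^{-c}\sum_{Z,D,\beta}|F_D(\beta)|^2\lesssim Q^{-c}\,\ell\,(HQ)^{2-4/\tau}.
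\]
Take $\tau$ close to $2$, and sum over the $\ell+1$ levels.
\end{proof}

\section{Minor Arcs}

Fix $k$, and let $I$ be an interval of length $X$. Let $\Theta\subset\T$ be the subgroup of order $C_2X$, with $C_2$ a large integer. For $W\ge10$, the symbol $W^+$ stands for a quantity of the form $\exp((\log W)^{O(1)})$, which may change from line to line.

\begin{lemma}\label{l:popular}
Let $|g|\le\mathbf 1_I$ and $\theta:I\to\Theta$, and put
\[
D(y)=\sum_xg(x)\mu_k(x-y)e(\theta(x)(x-y)).
\]
If $\sum_y|D(y)|\ge X/W$, then $\theta$ is constant on a subset of the support of $g$ with at least $X/W^+$ elements.
\end{lemma}

\begin{proof}[Proof of Lemma~\ref{l:minor}]
Let $J$ be the largest $j$ in \eqref{e:dec}. In estimating $C[E_k]f$ on $I$, we may assume that $f$ is supported on a concentric interval of length $CX$. We claim that
\begin{equation}\label{e:infty}
\sum_{x\in I}C[E_k]f(x)\lesssim e^{-k^c}X\qquad\text{if }|f|\le1 .
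\end{equation}
By Bernstein's inequality for trigonometric polynomials, we may restrict $\theta$ to $\Theta$ at the cost of a factor $2$. Choose a maximizing $\theta(x)$, and let $I_\beta=\{x\in I:\theta(x)=\beta\}$. Put $\delta=2^{-\epsilon J}$ with $\epsilon$ small.

There are at most $1/\delta$ sets $I_\beta$ with more than $\delta X$ elements. By \eqref{e:circle} and Plancherel's theorem, each contributes $O(2^{-cJ}X)$. Their total is acceptable for small $\epsilon$.

On the union of the other sets $I_\beta$, we estimate the terms of \eqref{e:dec} separately. Lemma~\ref{l:popular}, with $g$ unimodular on this union, shows that $\mu_k$ contributes $\lesssim X\exp(-cJ^c)$. By Lemmas \ref{l:major} and \ref{l:dom}, $\kappa_k\Omega_j$ contributes $O(2^{-cj}X)$. For a second bound on this term, note that
\[
\Bigl|\sum_u\kappa_k(u)e(\beta u)f(x-u)\Bigr|\le a(\beta):=\int_\T|\widehat{\kappa_k}(\xi)|\,|\widehat f(\beta+\xi)|\,d\xi .
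\]
We have $\|\widehat{\kappa_k}\|_1\lesssim1/X$ and $\sum_{\beta\in\Theta}|\widehat f(\beta+\xi)|^2\lesssim X^2$. Hence $\sum_{\beta\in\Theta}a(\beta+\rho)^2\lesssim1$ for every $\rho$. So $\kappa_k\Omega_j$ contributes at most
\[
\sum_{\rho\in\cR_j}\ \sum_{\beta:\,|I_\beta|\le\delta X}|I_\beta|\,a(\beta+\rho)\lesssim4^j\delta^{1/2}X .
\]
Since $\sum_j\min(2^{-cj},4^j\delta^{1/2})\lesssim\delta^c$, this proves \eqref{e:infty}.

Next we claim that for some $r_0<2$,
\begin{equation}\label{e:improve}
\|C[E_k]f\|_{r_0'}\lesssim X^{1/r_0'-1/r_0}\|f\|_{r_0}.
\end{equation}
For $j\le J$, the operator $C[\kappa_k\Omega_j]$ has norm $O(2^{-cj})$ on $\ell^2$, and norm $O(4^j/X)$ from $\ell^1$ to $\ell^\infty$. After linearizing, interpolation gives bounds that are summable in $j$ if $r_0$ is close to $2$.

For $C[\mu_k]$, enlarge $|\psi|$ to a nonnegative smooth function and drop the modulation. Decompose the resulting convolution as in \eqref{e:circle}, now with $2^J\simeq N^c$. The pieces $\kappa_k\Omega_j$ obey the same two bounds, by \eqref{e:circle}. The remainder has norm $O(N^{-c})$ on $\ell^2$, and $O(1)$ from $\ell^1$ to $\ell^\infty$. Interpolation proves \eqref{e:improve}.

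Finally, interpolate between \eqref{e:infty} and \eqref{e:improve}. For $r_0<r<2$ and arbitrary $f,g$ we obtain, with a smaller $c$,
\[
\sum_{x\in I}C[E_k]f(x)|g(x)|\lesssim e^{-k^c}X\min_IM_rf\cdot\min_IM_rg .
\]
Sum over a partition of $\Z$ into intervals $I$.
\end{proof}

The proof of Lemma~\ref{l:popular} rests on two groups of known results. The first is the case of \cite[Theorem 1.1]{KKL} concerning polynomial corners. Write $\Delta_hf=f\cdot\overline{f(\cdot+h)}$.

\begin{prior}\label{t:KKL}
Let $a$ be the leading coefficient of $P$. There is an integer $t=t(d)$ with the following property. Let $f_0,f_1,f_2$ be bounded by one and supported on $[Y]^2$, and let $C\delta^{-C}\le N'\lesssim Y^{1/d}$. If
\[
\Bigl|\sum_{x,z}\E_{n\in[N']}f_0(x,z)f_1(x-P(n),z)f_2(x,z+P(n))\Bigr|\ge\delta Y^2,
\]
then
\[
\sum_{x,z}\E\,\Delta_{(ah_1,0)}\cdots\Delta_{(ah_t,0)}\Delta_{(ah_{t+1},ah_{t+1})}\cdots\Delta_{(ah_{2t},ah_{2t})}f_1(x,z)\gtrsim\delta^CY^2.
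\]
Here the $h_i$ are independent, and each is the difference of two independent uniform integers in $[-N'^d,N'^d]$.
\end{prior}

The second group concerns nilsequences $F(\sg(y)\Gamma)$, where $\sg$ is a polynomial sequence on a filtered nilmanifold $G/\Gamma$ of bounded degree. We use the definitions of \cite{Leng,LSS}. Say that the nilsequence has \emph{size $W$} if $\dim G\le\log W$, and the complexity of $G/\Gamma$ and the Lipschitz norm of $F$ are at most $W$. Write $G_{(\sigma)}$ for the $\sigma$th term of the lower central series.

\begin{prior}\label{t:nil}
\textup{(i)} If $|f|\le1$ and $\|f\|_{U^{s+1}[Y]}\ge1/W$, then there is a nilsequence of degree $s$ and size $W^+$ with $|\E_{y\in[Y]}f(y)F(\sg(y)\Gamma)|\ge1/W^+$.

\textup{(ii)} Let $F(\sg(y)\Gamma)$ have size $W$, let $G$ have step $\sigma$, and let $F$ have a vertical frequency $\xi$ of height at most $W$ with respect to $G_{(\sigma)}$. Suppose $Y\ge W^+$ and $|\E_{y\in[Y]}F(\sg(y)\Gamma)|\ge1/W$. Then there are at most $\dim G$ horizontal characters $\eta_i:G\to\R$ of height at most $W^+$ with two properties. Each $\eta_i\circ\sg$ is $W^+$-major at scale $Y$, and $\xi$ vanishes on $G'_{(\sigma)}$, where $G'=\bigcap\ker\eta_i$.

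\textup{(iii)} For a nilsequence of size $W$, let $\eta_i$ be horizontal characters of height at most $W$, with each $\eta_i\circ\sg$ being $W$-major at scale $Y$. Then $\sg=\varepsilon\sg'\gamma$ for polynomial sequences as follows. The sequence $\sg'$ takes values in $\bigcap\ker\eta_i$. The sequence $\varepsilon$ is $(W^+,Y)$-smooth. The sequence $\gamma$ is $W^+$-rational, and $\gamma\Gamma$ has period at most $W^+$.
\end{prior}

Part (i) is the inverse theorem of Leng, Sah and Sawhney \cite[Theorem 1.2]{LSS}. Part (ii) is Leng's equidistribution theorem \cite{Leng}, and (iii) is the factorization that accompanies it; see also \cite[\S5 and Appendix B]{LSS}. We also use the facts from the appendices of \cite{Leng} that vertical Fourier expansion, bounded translations, and passage to $W$-rational subgroups and quotients increase size $W$ to at most $W^+$.

\begin{proof}[Proof of Lemma~\ref{l:popular}]
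The conclusion is trivial if $N\le W^+$, so we may take $N$ larger than every quantity $W^+$ below. After a translation, $I$ and the support of $D$ lie in $[Y]$, with $Y\simeq X$. Note that $|D|\lesssim1$. For any function $\Psi$,
\begin{equation}\label{e:dual}
\sum_yD(y)\Psi(y)=\sum_xg(x)\,\frac1N\sum_n\psi(n/N)e(\theta(x)P(n))\Psi(x-P(n)).
\end{equation}

\emph{A Gowers norm of $D$ is large.} With $\Psi=\overline D$, both sides of \eqref{e:dual} are $\gtrsim X/W^2$. By partial summation we may replace the weight $\psi(n/N)$ by the indicator of $\pm[N']$, where $N/W^2\lesssim N'\lesssim N$. Apply Theorem~\ref{t:KKL}, to $P(\pm n)$, with
\[
f_0=g(x)e(-\theta(x)z),\qquad f_1=c\,\overline{D(x)},\qquad f_2=e(\theta(x)z).
\]
Here $f_1,f_2$ are cut off to $[Y]^2$, and $f_0$ is cut off to $z$ in a central interval of length $X$. As $f_1$ does not depend on $z$ apart from the cutoff, the conclusion says the following. For at least $W^{-C}Y^{2t-1}$ tuples $(h_2,\dots,h_{2t})$, the average over $h_1$ of $\sum_x\Delta_{ah_1}\cdots\Delta_{ah_{2t}}D(x)$ is at least $W^{-C}Y$. For these tuples, $\Delta_{ah_2}\cdots\Delta_{ah_{2t}}D$ has a Fourier coefficient of size $W^{-C}Y$. Hence $\|D\|_{U^{s+1}[Y]}\ge W^{-C}$ with $s=2t$.

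By Theorem~\ref{t:nil}(i), there is a nilsequence of degree $s$ and size $W^+$, and a progression $\mathcal P\subset[Y]$, at first equal to $[Y]$, such that
\begin{equation}\label{e:nilcorr}
\Bigl|\sum_{y\in\mathcal P}D(y)F(\sg(y)\Gamma)\Bigr|\ge X/W^+ .
\end{equation}
We will lower the step of $G$ while keeping \eqref{e:nilcorr}.

\emph{Two consequences of \eqref{e:nilcorr}.} The progression $\mathcal P$ must have difference at most $W^+$. So the set of $n$ with $x-P(n)\in\mathcal P$ is a union of at most $W^+$ progressions, each with difference at most $W^+$. By \eqref{e:dual} and partial summation, at least $X/W^+$ points $x$ in the support of $g$ satisfy
\begin{equation}\label{e:orbit}
\bigl|\E_{n\in[N']}e(-\theta(x)R(n))F(\sg(R(n))\Gamma)\bigr|\ge1/W^+.
\end{equation}
Here $R(n)=x-P(un+b)$, and the integers $1\le u\le W^+$, $|b|\lesssim N$ and $N/W^+\le N'\lesssim N$ depend on $x$.

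The polynomial $R$ has degree $d$ and integer coefficients $|R_i|\le W^+N^{d-i}$. We claim that for any real polynomial $\phi=\sum_{l\le s}\alpha_ly^l$,
\begin{equation}\label{e:compose}
\phi\circ R\text{ is $W^+$-major at scale $N'$}\ \Longrightarrow\ \phi\text{ is $W^+$-major at scale $Y$}.
\end{equation}
Indeed, the coefficient of $n^{ld}$ in $\phi\circ R$ is $\alpha_lR_d^l+\sum_{l'>l}\alpha_{l'}z_{l,l'}$, with integers $|z_{l,l'}|\le W^+X^{l'-l}$. The claim follows by downward induction on $l$.

\emph{Lowering the step.} Suppose $G$ has step $\sigma\ge2$. By vertical Fourier expansion, we may assume in \eqref{e:nilcorr} that $F$ has a vertical frequency $\xi$ of height at most $W^+$ with respect to $G_{(\sigma)}$. If $\xi=0$, we pass to $G/G_{(\sigma)}$.

Otherwise fix one $x$ satisfying \eqref{e:orbit}. The sequence $n\mapsto(\sg(R(n)),-\theta(x)R(n))$ is polynomial on $G\times\R$, for the filtration of degree $sd$ built from the groups $G_{\lceil i/d\rceil}$. Apply Theorem~\ref{t:nil}(ii) to it. We get horizontal characters $(\eta_i,m_i)$ of $G\times\R$, with $m_i\in\Z$.

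If some $m_i$, say $m_1$, is nonzero, replace the $\eta_i$ by $m_1\eta_i-m_i\eta_1$. In either case we now have horizontal characters $\eta_i$ of $G$ with each $\eta_i\circ\sg\circ R$ being $W^+$-major at scale $N'$. Their joint kernel $G'$ is the projection to $G$ of the joint kernel in $G\times\R$. Commutators do not see the factor $\R$, so $\xi$ vanishes on $G'_{(\sigma)}$.

By \eqref{e:compose}, Theorem~\ref{t:nil}(iii) applies to $\sg$ itself at scale $Y$. Write $\sg=\varepsilon\sg'\gamma$. Split $\mathcal P$ into at most $W^+$ progressions, on each of which $\gamma\Gamma$ equals a constant $\gamma_0\Gamma$, and $\varepsilon$ is so close to a constant $\varepsilon_0$ that the error in \eqref{e:nilcorr} is negligible. We take $\gamma_0$ to be $W^+$-rational and of size at most $W^+$. On one of these progressions, \eqref{e:nilcorr} holds for
\[
F'(\gamma_0^{-1}\sg'(y)\gamma_0\Gamma),\qquad F'=F(\varepsilon_0\gamma_0\,\cdot).
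\]
The group $G'$ contains $[G,G]$, so $\gamma_0^{-1}\sg'\gamma_0$ takes values in $G'$. The function $F'$ is invariant under the central subgroup $G'_{(\sigma)}$. We have therefore obtained \eqref{e:nilcorr} on $G'/G'_{(\sigma)}$, which has step less than $\sigma$.

\emph{The abelian case.} After at most $s$ repetitions, $G$ is abelian. Fourier expansion lets us assume that $F(\sg(y)\Gamma)=e(\phi(y))$, with $\phi$ a real polynomial of degree at most $s$. For each $x$ satisfying \eqref{e:orbit}, Weyl's inequality and \eqref{e:compose} show that $\phi(y)-\theta(x)y$ is $W^+$-major at scale $Y$. If $\alpha_1$ is the linear coefficient of $\phi$, then $\|q(\alpha_1-\theta(x))\|\le W^+/Y$ for some $1\le q\le W^+$. At most $W^+$ points of $\Theta$ have this property, and $\alpha_1$ does not depend on $x$. So one of them equals $\theta(x)$ for at least $X/W^+$ points $x$.
\end{proof}

\section{Wiener--Wintner Averages}

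\begin{proof}[Proof of Theorem~\ref{t:WW}]
We may assume $p<\infty$. Since $\sup_\theta|A_N^\theta f|\le A_N^0|f|$, Theorem~\ref{t:B}(i) shows that both conclusions are preserved under limits in $L^p$. If $f$ is an eigenfunction, then off a fixed null set $A_N^\theta f$ is $f$ times a normalized Weyl sum, which converges for every $\theta$. It remains to prove that $\sup_\theta|A_N^\theta f|\to0$ almost everywhere when $|f|\le1$ and $f$ is orthogonal to all eigenfunctions.

Write $\widetilde C[\nu]f(x)=\sup_\theta|\sum_u\nu(u)e(\theta u)f(T^ux)|$. Given $\epsilon>0$, there is a finite family of smooth $\psi$, compactly supported in $(0,\infty)$, with the following property. For large $k$ and $2^{k-1}<N\le2^k$, the weight $N^{-1}\mathbf 1_{[N]}(n)$ is within $\epsilon$ in $\ell^1$ of $2^{-k}\psi(n/2^k)$ for some $\psi$ in the family. So it suffices to show that $\widetilde C[\mu_k]f\to0$ almost everywhere for each $\psi$.

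Lemmas \ref{l:major}, \ref{l:minor} and \ref{l:dom} give $\ell^2$ bounds, and Calder\'on's transference principle turns them into
\[
\|\widetilde C[E_k]f\|_2\lesssim e^{-k^c},\qquad
\Bigl\|\sup_{k\ge k_j}\widetilde C[\kappa_k\Omega_j]f\Bigr\|_2\lesssim2^{-cj}.
\]
Hence, almost everywhere, $\widetilde C[E_k]f\to0$ and $\sum_j\sup_{k\ge k_j}\widetilde C[\kappa_k\Omega_j]f<\infty$.

For fixed $j$, the function $\Omega_j$ is a trigonometric polynomial. Theorem~\ref{t:B}(ii), applied to $T$ and $T^{-1}$, and partial summation give $\widetilde C[\kappa_k\Omega_j]f\to0$ almost everywhere. The result follows from \eqref{e:dec} and dominated convergence in $j$.
\end{proof}

\section{Sparse Bounds and Weighted Inequalities}

It remains to pass from $B_r$ to a sparse form. The argument is a standard one with stopping intervals.

\begin{proposition}\label{p:sparse}
Let $r>1$. For finitely supported $f,g$ there is a sparse form with $B_r(f,g)\lesssim\Lambda_r(f,g)$.
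\end{proposition}

\begin{proof}
We have $M_rf(x)\lesssim\sup\langle f\rangle_{I,r}$, the supremum being over dyadic intervals $I\ni x$. Two such intervals are nested. Therefore $M_rf\,M_rg\lesssim\Pi(f,g)+\Pi(g,f)$, where
\[
\Pi(f,g)(x)=\sup_{I\ni x}\langle g\rangle_{I,r}\,M_r(f\mathbf 1_{3I})(x).
\]
By symmetry, assume that $\Pi(f,g)$ has the larger sum.

Let $A$ be large. For $m\in\Z$, let $\mathcal S_m$ consist of the maximal dyadic intervals with $\langle g\rangle_{I,r}>A^m$. These satisfy $\langle g\rangle_{I,r}\le2A^m$. By the weak type inequality for $M_r$, the members of $\mathcal S_{m+1}$ cover at most half of each $I\in\mathcal S_m$. So $\mathcal S=\bigcup_m\mathcal S_m$ is sparse, and
\[
\Pi(f,g)\le A\sum_{I\in\mathcal S}\langle g\rangle_{I,r}\mathbf 1_I\,M_r(f\mathbf 1_{3I}).
\]
Since $r>1$, Kolmogorov's inequality gives $\sum_{x\in I}M_r(f\mathbf 1_{3I})(x)\lesssim|I|\langle f\rangle_{I,r}$.
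\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:wtd}]
By \eqref{e:goal} and H\"older's inequality,
\[
|\langle C_Pf,g\rangle|\lesssim\|M_rf\|_{\ell^p(w)}\|M_rg\|_{\ell^{p'}(w^{1-p'})}.
\]
The two hypotheses on $w$ are exactly those under which Muckenhoupt's theorem bounds $M_r$ on these two spaces.
\end{proof}

\end{document}
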